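# Blow-up of wave maps into the hyperbolic plane, and naked singularities from smooth vacuum data in six dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that wave maps from $\mathbb R^{1+d}$ to the hyperbolic plane can blow up from smooth data for every $d\ge3$. The construction also works with gravity, at every coupling strength. It gives naked singularities with incomplete null infinity from $C^\infty$ data, for the Einstein–axion–dilaton equations on $\mathbb R^3$ and for the Einstein vacuum equations on $\mathbb R^3\times\mathbb T^2$. The proofs use no computer assistance.

## 1. Introduction

Let $(\mathbb H^2,\mathfrak h)$ have curvature $-1$. For $\alpha\ge0$, a Lorentzian 4-metric $g$ and a map $\phi$ into $\mathbb H^2$, consider
$$\operatorname{Ric}(g)=\alpha\,\phi^*\mathfrak h,\qquad \tau(\phi):=\operatorname{tr}_g\nabla d\phi=0. \tag{1}$$
For $\alpha=0$ and flat $g$ this is the wave map equation. For $\alpha=\frac12$ it is the Einstein–axion–dilaton system.

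### Previous results

*Wave maps.* Wave maps $\mathbb R^{1+2}\to\mathbb H^2$ are globally regular (Krieger–Schlag [14], Sterbenz–Tataru [19], Tao [20]). In three space dimensions, Shatah [18] found blow-up for the sphere. For negatively curved targets, blow-up was proved for $d=7$ by Cazenave, Shatah and Tahvildar-Zadeh [5], for $d\ge8$ by Donninger and Glogić [11], and recently in dimension six [22]. These examples use specially constructed targets. To my knowledge, the problem was open for all negatively curved targets when $d=3,4,5$, and for hyperbolic targets in every dimension $d\ge3$.

*Naked singularities.* Christodoulou's scalar field examples [7], their five-dimensional vacuum lifts by An and Zhang [1], and the vacuum examples of Rodnianski and Shlapentokh-Rothman [17] all start from data of limited regularity. Smooth examples exist for dust [6] and perfect fluids [13]. Bizoń and Wasserman [3] treated self-similar wave maps into $S^3$ at small coupling.

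For one scalar field, Reiterer and Trubowitz [16] gave a computer-assisted construction of a smooth interior region. Cicortas and Kehle [9] constructed different smooth exterior regions. I know of no earlier proof that smooth vacuum data, with asymptotically flat or Kaluza–Klein asymptotics, can produce an incomplete null infinity.

### New results

**Theorem 1.** *There are infinitely many real-analytic wave maps into the upper half-plane of the form*
$$\phi(t,x)=|t|^{\nu}\,\Phi(|x|/|t|),\qquad \nu>0,$$
*defined on a cone $\{t<0,\ |x|<(1+\delta)|t|\}\subset\mathbb R^{1+3}$ with $\delta>0$. They satisfy $|\partial_t\phi(t,0)|_{\mathfrak h}=c/|t|$ with $c>0$.*

*Consequently, for every $d\ge3$ there are smooth wave map data on $\mathbb R^d$ with values in $\mathbb H^2$, constant with zero velocity outside a compact set, whose solution blows up in finite time.*

The range of dimensions is sharp. Composing with a totally geodesic immersion gives blow-up for every complete hyperbolic manifold of dimension at least two, including closed surfaces. It also gives blow-up for every symmetric space of noncompact type.

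We define incompleteness of null infinity as in [8, 17]. Take an outgoing null cone in the asymptotic region, with affine generator $L$. From it, send ingoing null geodesics with initial tangent $\underline L$, where $g(L,\underline L)=-2$. Future null infinity is *incomplete* if their affine lengths stay bounded as the starting point tends to infinity.

**Theorem 2.** *Let $\alpha>0$. There are $C^\infty$, complete, spherically symmetric data for (1) on $\mathbb R^3$, equal outside a compact set to a static Schwarzschild slice with constant $\phi$, whose maximal globally hyperbolic future development has these properties:*

1. *No symmetry sphere is trapped, and every outgoing radial null geodesic reaches infinity.*
2. *The scalar curvature blows up at the centre in finite proper time.*
3. *Future null infinity is incomplete.*

**Theorem 3.** *There are $C^\infty$ complete data for the Einstein vacuum equations on $\mathbb R^3\times\mathbb T^2$, equal outside a compact set to a Schwarzschild slice times a flat torus, that form a naked singularity. In their maximal future development, every point can send a light ray to infinity, an eigenvalue of the curvature operator is unbounded, and future null infinity is incomplete.*

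No stability is claimed, so these theorems do not contradict weak cosmic censorship for generic data. They do not cover the four-dimensional vacuum equations.

### Method

The starting point is an idea of Kurylev, Lassas and Uhlmann [15]. When the differentials of the scalar fields have full rank, the conservation law can be solved pointwise for the sources in the field equations. In our setting,
$$\operatorname{div}\mathbf T=\langle\tau(\phi),d\phi\rangle,\qquad \mathbf T=h-\tfrac12(\operatorname{tr}h)g,\quad h=\phi^*\mathfrak h. \tag{2}$$
Where $d\phi$ has rank two, conservation therefore forces $\tau(\phi)=0$. So we solve for the stress tensor first and recover $\phi$ afterwards. Tao [21] also constructed the stress tensor first, for a system whose nonlinearity he was free to design.

In the stress variables there is an explicit solution that is singular on the axis but smooth across the past light cone. We replace its singular core by a small regular one. Matching of this kind is classical for supercritical equations [4, 10]. The transversality it requires is proved here by a monodromy argument.

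Self-similar solutions of (1) with $\alpha=\frac12$ were found numerically in [12] and, in the symmetry class used here, in [2]. We do not use those computations.

## 2. Reduction through the conservation law

For $\nu>0$, write the hyperbolic metric on $\mathbb R^2$ as
$$\mathfrak h=F^2d\theta^2+F^{-2}d\kappa^2,\qquad F=\sqrt{\kappa^2+\nu^2}.$$
With $\kappa=\nu\sinh R$ this is $dR^2+\nu^2\cosh^2R\,d\theta^2$. The corresponding point of the upper half-plane is $e^{\nu\theta}(\tanh R+i\operatorname{sech}R)$.

Our ansatz is
$$g=W\big[dr^2-(r\,ds-y\,dr)^2\big]+r^2d\omega^2,\qquad \theta=\log r+\Theta(s),\qquad \kappa=\kappa(s). \tag{3}$$
Here $y$ and $W=1+\lambda>0$ are functions of $s$, and $d\omega^2$ is the round metric. A prime denotes $d/ds$. Put
$$S=r\partial_r,\qquad T=\partial_s,\qquad E=S+yT,\qquad D_\pm=E\pm T.$$
Then $E\perp T$ and $g(E,E)=-g(T,T)=Wr^2$, so $D_\pm$ are null. We take $T$ to be future directed. Define
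$$A=h(D_-,D_-),\quad B=h(D_+,D_+),\quad C=h(D_-,D_+),\quad J=-2\kappa'.$$
The target area form is $d\theta\wedge d\kappa$, and $2S=(1+y)D_-+(1-y)D_+$. Hence
$$AB=C^2+J^2,\qquad 4F^2=(1+y)^2A+(1-y)^2B+2(1-y^2)C. \tag{4}$$

**Lemma 4.** *Suppose that*
$$y'=\lambda-1,\qquad \lambda=\tfrac\alpha4\big[(1+y)A+(1-y)B\big]. \tag{5}$$
*Then $\operatorname{div}\mathbf T=0$ is equivalent to*
$$(y+1)A'=-2(\lambda A+C),\qquad (y-1)B'=-2(\lambda B+C). \tag{6}$$
*If (6) holds, then $\operatorname{Ric}=\alpha h$. If also $J\ne0$, then $\tau(\phi)=0$.*

*Proof.* Let $g_Q$ be the two-dimensional part of (3). Its volume form is $Wr\,dr\,ds$, and $\nabla r=E/(Wr)$. Thus
$$|\nabla r|^2=1/W,\qquad \operatorname{div}_Q(r\nabla r)=(2+y')/W=1.$$
The second identity says that the spherical part of $\operatorname{Ric}$ vanishes. It also gives $\nabla^2r(D_+,D_-)=\lambda r$. In null coordinates with $D_-=r\partial_u/r_u$ and $D_+=r\partial_v/r_v$, this reads $rr_{uv}=\lambda r_ur_v$.

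In those coordinates,
$$(\operatorname{div}\mathbf T)_u=g^{uv}r^{-2}\big[\partial_v(r^2h_{uu})+2rr_uh_{uv}\big].$$
Substitute $r^2h_{uu}=r_u^2A$ and $r^2h_{uv}=r_ur_vC$. The bracket becomes $r^{-1}r_u^2r_v(D_+A+2\lambda A+2C)$. The $v$ component is symmetric. This proves the equivalence.

Differentiating $|\nabla r|^2=1/W$ gives
$$\operatorname{Ric}(D_\pm,D_\pm)=-\tfrac2r\nabla^2r(D_\pm,D_\pm)=2\lambda+2(y\pm1)\lambda'/W.$$
Equations (5) and (6) give $\lambda'=\frac\alpha4W(B-A)$. So these components equal $\alpha B$ and $\alpha A$.

Consequently $\operatorname{Ric}-\alpha h=\psi g_Q$ for a function $\psi$. The trace reversal of this tensor is $-\psi r^2d\omega^2$, whose divergence is $2\psi\,dr/r$. The Bianchi identity and $\operatorname{div}\mathbf T=0$ give $\psi=0$. The last assertion follows from (2). ∎

If $\alpha=0$, we may take $y=-s$. Then $g$ is the Minkowski metric, with time coordinate $rs$.

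### The outer system

Put $Z=C+iJ$ and $U=(A,Z,\kappa)$. Define $B=|Z|^2/A$, define $F^2$ by (4), and define $\lambda$ by (5). Consider
$$
\begin{aligned}
(y+1)A'&=-2(\lambda A+C),\qquad \kappa'=-J/2,\\
(y^2-1)Z'&=-2(y\lambda+i\kappa)Z+(1-y)B-(1+y)A.
\end{aligned}\tag{O}
$$
We use $y$ as the independent variable, so $'=(\lambda-1)\partial_y$.

**Lemma 5.** *Solutions of (O) satisfy (6), and $\nu^2:=F^2-\kappa^2$ is constant. If $A,J,\nu^2>0$ and $|\lambda|<1$, a solution of (O) defines a solution (3) of (1).*

*Proof.* The equation for $Z$ gives
$$(y^2-1)(AB)'=-4y\lambda AB+2C\big[(1-y)B-(1+y)A\big].$$
Subtracting $(y^2-1)A'B=-2(y-1)B(\lambda A+C)$ gives the equation for $B$. Next,
$$
\begin{aligned}
(4F^2)'={}&(\lambda-1)\big[2(1+y)A-2(1-y)B-4yC\big]\\
&-2(1+y)(\lambda A+C)-2(y-1)(\lambda B+C)\\
&-2\big[2\kappa J-2y\lambda C+(1-y)B-(1+y)A\big]\\
={}&-4\kappa J=(4\kappa^2)'.
\end{aligned}
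$$

Define a radial tensor $h$ by its components $A,B,C$ in the frame $D_\pm$. Then $h(S,S)=F^2$, and the determinant of $h$ in the frame $(S,T)$ is $J^2/4=\kappa'^2$. Set $\Theta'=h(S,T)/F^2$. Completing the square gives $h=F^2d\theta^2+F^{-2}d\kappa^2$. So $h=\phi^*\mathfrak h$, and Lemma 4 applies. ∎

By the equation for $B$, system (O) is invariant under the reflection
$$(y,A,B,Z,\kappa)\longmapsto(-y,B,A,Z,-\kappa). \tag{7}$$

Set
$$\gamma=\frac{\alpha}{1+\alpha},\qquad \nu_*=1-\gamma,\qquad w=\sqrt{1-\gamma^2}.$$
Substitution shows that (O) has the solution
$$U_*:\qquad A=B=2\nu_*,\qquad Z=2\nu_*(-\gamma+iw),\qquad \kappa=wy. \tag{8}$$
It has $\lambda=\gamma$ and $\nu=\nu_*$, and it is fixed by (7). For $\alpha=0$ it is the wave map $\phi=-t+i|x|$.

### The inner system

For $y>1$ and $\kappa>0$, define
$$\rho=\frac1y,\quad a=\rho^2F^2,\quad b=\frac{yJ}{2F},\quad \zeta=h(S,E),\quad \xi=F^{-2},\quad N=\frac{\kappa}{F}=\sqrt{1-\nu^2\xi}.$$
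In the orthonormal frame $(F^{-1}\partial_\theta,\partial_R)$,
$$q:=d\phi(E)=(\rho\zeta/\sqrt a,\,-b),\qquad p:=d\phi(T)=\rho q-(\sqrt a,0).$$
Therefore
$$A=|q-p|^2,\quad B=|q+p|^2,\quad C=|q|^2-|p|^2,\quad J=2\sqrt a\,b,\quad \kappa=y\sqrt{a-\nu^2\rho^2}. \tag{9}$$
Write $\mathbf x=(a,b,\zeta)$. For fixed $y>1$, the map $U\mapsto(\nu,\mathbf x)$ is an analytic change of variables near $U_*(y)$, with inverse (9).

The wave map equations are $\Box R=F\kappa\,|\nabla\theta|^2$ and $\operatorname{div}(F^2\nabla\theta)=0$. For functions $f_1,f_2$ of $s$,
$$Wr^2\operatorname{div}\frac{f_1E-f_2T}{Wr^2}=2f_1+(yf_1-f_2)'.$$
So the wave map equations become
$$
\begin{aligned}
2b+\big(y(1-\rho^2)b\big)'&=N\big[a-2\rho^2\zeta-(1-\rho^2)\xi\zeta^2\big],\\
2\zeta+\big(y[(1-\rho^2)\zeta+a]\big)'&=0.
\end{aligned}
$$
Let $d\sigma=ds/y$, and denote $d/d\sigma$ by a dot. We have $\rho^2=a\xi$, and (5) gives $\dot\rho=(1-\lambda)\rho$. The equations take the autonomous form
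$$
\begin{aligned}
\dot a&=2a(1-\lambda-Nb),\qquad \dot\xi=2Nb\,\xi,\\
(1-a\xi)\dot b&=-\Gamma b+N\big[a-2a\xi\zeta-(1-a\xi)\xi\zeta^2\big],\\
(1-a\xi)\dot\zeta&=-\Gamma\zeta-a(1-\lambda-2Nb),
\end{aligned}\tag{I}
$$
where
$$\lambda=\alpha\Big[\tfrac a2+(1-a\xi)\big(\zeta-\tfrac12b^2-\tfrac12\xi\zeta^2\big)\Big],\qquad \Gamma=1+\lambda-(1-\lambda)a\xi .$$

By Lemma 5, the change of variables conjugates (O) to (I) near $U_*$.

Conversely, take a solution of (I) with $a,\xi,W>0$, $a\xi<1$ and $\nu^2\xi<1$. Set $y=(a\xi)^{-1/2}$, $\kappa=N/\sqrt\xi$ and $\dot\Theta=\xi\zeta-1$. This gives a wave map satisfying (5). By (2) and Lemma 4, it solves (1).

## 3. Solutions regular at the cone or at the axis

We use two classical facts about analytic ODEs depending analytically on parameters.

**Briot–Bouquet.** Consider $xV_x=G(x,V)$ with $G(0,V_0)=0$. If $\partial_VG(0,V_0)$ has no positive integer eigenvalue, there is a unique analytic solution with $V(0)=V_0$. It depends analytically on the parameters if $V_0$ does.

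**Frobenius.** Consider $xV_x=L(x)V$. If no two eigenvalues of $L(0)$ differ by a nonzero integer, there is a fundamental matrix $\Psi(x)x^{L(0)}$. Here $\Psi(0)=\mathrm{Id}$, and $\Psi$ is analytic in $x$ and the parameters.

### The past light cone $y=1$

Write (O) as $(y-1)U_y=\mathcal G(y,U)$. At $y=1$ we have $\lambda=\alpha A/2$ and $F^2=A$. There the $A$ and $\kappa$ components of $\mathcal G$ vanish, and
$$\mathcal G_Z(1,U)=\frac{(\lambda+i\kappa)Z+A}{1-\lambda}. \tag{10}$$
The Jacobian at $U_*(1)$ is diagonalizable, with eigenvalues
$$0,\quad 0,\quad \mu,\quad \bar\mu,\qquad\text{where } \mu=\frac{\gamma+iw}{\nu_*}\notin\mathbb R. \tag{11}$$
For $(\nu,k)$ near $(\nu_*,w)$, Briot–Bouquet gives an analytic solution whose values at $y=1$ are
$$\kappa=k,\qquad A=\nu^2+k^2,\qquad Z=-A/(\lambda+ik).$$
We call these the *cone solutions*. At $(\nu_*,w)$ the cone solution is $U_*$. On any fixed compact subinterval of $(-1,\infty)$, they exist and depend analytically on $(\nu,k)$ near that point.

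### The axis

The point $(a,b,\zeta,\xi)=(0,0,0,\varepsilon^2)$ is an equilibrium of (I). Its linearization $L$ has eigenvalues $2,-1,-1,0$. With $N_0=\sqrt{1-\nu^2\varepsilon^2}$, an eigenvector for the eigenvalue $2$ is
$$V_0=(1,\ N_0/3,\ -1/3,\ N_0^2\varepsilon^2/3).$$
Put $X=e^{2\sigma}$ and $(a,b,\zeta,\xi-\varepsilon^2)=XV(X)$. Then $2XV_X=(L-2)V+O(X)$, with analytic remainder. Briot–Bouquet gives a solution with $V(0)=V_0$, analytic in $(X,\varepsilon,\nu)$ near $(0,0,\nu_*)$. We call these the *axis solutions*. They satisfy
$$\xi(\sigma)=\varepsilon^2\exp\Big(2\int_{-\infty}^\sigma Nb\Big). \tag{12}$$

For $\varepsilon>0$ they are regular on the axis. To see this, put $t=-re^{-\sigma}$. Then $X=r^2/t^2$ and
$$g=-\frac{WX}{a\xi}\,dt^2+W\,dr^2+r^2d\omega^2.$$
The coefficients are positive analytic functions of $X$, and $W=1+O(X)$. Also $\kappa$ and $\theta-\log|t|=\sigma+\Theta$ are analytic in $X$, because $1+\dot\Theta=\xi\zeta=O(X)$. Thus $g$ and $\phi$ are analytic in Cartesian coordinates.

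Let $\mathfrak t$ be the proper time remaining along the axis until $t=0$. It is proportional to $|t|$. Since $F=1/\varepsilon$ on the axis, there we have
$$\Big|\frac{d\phi}{d\mathfrak t}\Big|=\frac1{\varepsilon\mathfrak t},\qquad \operatorname{Scal}(g)=-\frac{\alpha}{(\varepsilon\mathfrak t)^2}. \tag{13}$$

**Lemma 6.** *The axis solution with $\varepsilon=0$ exists for all $\sigma$ and has $a,W>0$. It lies in the plane $a+\zeta=2b$, and it converges to $\mathbf x_*=(w^2,\nu_*,\nu_*^2)$ as $\sigma\to\infty$.*

*Proof.* Here $\xi=0$ and $N=1$. The quantity $I=a+\zeta-2b$ satisfies $\dot I=-WI$. Since $I\to0$ and $W\to1$ as $\sigma\to-\infty$, we have $I\equiv0$.

On this plane, $\lambda=\alpha(2b-\frac12a-\frac12b^2)$. Differentiation gives $\dot W=2W(\alpha b-\lambda)$, so $W$ stays positive. So does $a$. With $n=a/W$,
$$\dot n=2(1+\alpha)n(\nu_*-b),\qquad \dot b=W(n-b),\qquad W=\frac{P(b)}{1+\alpha n/2}, \tag{14}$$
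where $P(b)=1+\alpha(2b-b^2/2)$. Define
$$\mathcal L=2(1+\alpha)\int_{\nu_*}^b\frac{x-\nu_*}{P(x)}\,dx+\int_{\nu_*}^n\frac{x-\nu_*}{x(1+\alpha x/2)}\,dx.$$
Each integral tends to $+\infty$ at both ends of its range, so $\mathcal L$ is proper on $\{n>0,\ P(b)>0\}$. By (14),
$$\dot{\mathcal L}=-\frac{2(1+\alpha)(b-\nu_*)^2}{1+\alpha n/2}.$$
The orbit is therefore global. LaSalle's principle gives $(n,b)\to(\nu_*,\nu_*)$. ∎

### Passage near $\mathbf x_*$

Near $\mathbf x_*$ and for small $\rho$, we have $\lambda\approx\gamma<1$. So we can use $\rho$ as the independent variable in (I):
$$\rho\,\mathbf x_\rho=G(\rho^2,\mathbf x,\nu).$$
The function $G$ is analytic, and $G(0,\mathbf x,\nu)$ does not depend on $\nu$.

The linearization of (14) has characteristic polynomial $x^2+(1+\gamma)x+2(1+\gamma)$. The equation $\dot I=-WI$ supplies the third eigenvalue, $-(1+\gamma)$. Hence $L_0=\partial_{\mathbf x}G(0,\mathbf x_*,\nu)$ has eigenvalues
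$$-\eta\pm i\beta,\quad -2\eta,\qquad\text{where } \eta=\frac{1+\gamma}{2\nu_*},\quad \beta=\frac{\sqrt{(1+\gamma)(7-\gamma)}}{2\nu_*}>0.$$
The real eigenplane $\Pi$ of the complex pair is $\{a+\zeta=2b\}$. Choose linear coordinates $\mathbb R^3=\mathbb C\times\mathbb R$ in which $\Pi=\mathbb C\times\{0\}$ and $L_0=\operatorname{diag}(-\eta+i\beta,-2\eta)$.

Briot–Bouquet gives an analytic solution $\mathbf x_s(\rho^2,\nu)$ with $\mathbf x_s(0,\nu)=\mathbf x_*$. In inner variables, (8) is
$$a=w^2+\nu_*^2\rho^2,\qquad b=\nu_*w/\sqrt a,\qquad \zeta=\nu_*^2.$$
By uniqueness, this is $\mathbf x_s(\rho^2,\nu_*)$.

Let $\Psi(\rho^2,\nu)\rho^{L_0}$ be the Frobenius matrix of the linearization about $\mathbf x_s$. Fix a small $\rho_0>0$, put $y_0=1/\rho_0$, and set
$$\mathbf z=(z,z_3)=\Psi^{-1}(\mathbf x-\mathbf x_s).$$
Uniformly for $\rho\le\rho_0$ and $\nu$ near $\nu_*$,
$$\rho\,\mathbf z_\rho=L_0\mathbf z+O(|\mathbf z|^2). \tag{15}$$

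**Lemma 7.** *There is $c\in\mathbb C\setminus\{0\}$ with the following property. For $(\varepsilon,\nu)$ near $(0,\nu_*)$ with $\varepsilon>0$, the axis solution reaches $\rho=\rho_0$, with $W>0$ throughout. Its value $\mathbf z(\varepsilon,\nu)$ there is continuous in $(\varepsilon,\nu)$, and*
$$|z-c\,\varepsilon^{\eta-i\beta}|\le\tfrac12|c|\,\varepsilon^\eta,\qquad z_3=O(\varepsilon^{2\eta}|\log\varepsilon|).$$

*Proof.* Fix a large $\sigma_1$, and let $\rho_1=\rho(\sigma_1)$. Let $(\varepsilon,\nu)\to(0,\nu_*)$. By continuous dependence and (12), $\rho_1/\varepsilon$ tends to a positive limit. By Lemma 6, $\mathbf z(\rho_1)\to(z_1,0)$ with $z_1\ne0$. We can make $|z_1|$ as small as we like by increasing $\sigma_1$.

Equation (15) gives $\rho\,\partial_\rho|\mathbf z|\le-\eta|\mathbf z|+O(|\mathbf z|^2)$. For small $|z_1|$, the solution therefore exists on $[\rho_1,\rho_0]$ and satisfies
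$$|\mathbf z(\rho)|\le2|\mathbf z(\rho_1)|(\rho_1/\rho)^\eta.$$
Variation of constants now gives
$$z(\rho_0)=(\rho_1/\rho_0)^{\eta-i\beta}\big[z(\rho_1)+O(|\mathbf z(\rho_1)|^2)\big],\qquad z_3(\rho_0)=O(\rho_1^{2\eta}|\log\rho_1|).$$
The implied constants do not depend on $\sigma_1$. Choose $\sigma_1$ so that the quadratic error is below $|z_1|/4$, and then take $(\varepsilon,\nu)$ close to $(0,\nu_*)$.

Finally, $W>0$ up to $\sigma_1$ by Lemma 6 and continuity. After $\sigma_1$, it stays close to $1+\gamma$. ∎

## 4. Transversality

Let $H(\nu,k)\in\mathbb R^3$ be the value of $\mathbf z$ at $\rho_0$ for the cone solution. The map $H$ is analytic, and $H(\nu_*,w)=0$.

**Lemma 8.** *The differential $dH$ at $(\nu_*,w)$ is injective, and its image is not $\Pi$.*

*Proof.* Linearize (O) at $U_*$ in the variables $(A,C,J,\kappa)$, and complexify. The coefficients are rational in $y$, with finite poles only at $\pm1$. Let $\mathcal V$ be the four-dimensional space of solution germs at $y=0$. For $f\in\mathcal V$, let $f^+$ and $f^-$ be its continuations to $y>1$ through the upper and lower half-planes.

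We use three operators on $\mathcal V$:

- the monodromy $\mathsf M$ around $y=1$, defined by $(\mathsf Mf)^+=f^-$;
- the involution $\mathsf R$ induced by the reflection (7);
- the product $\mathsf K=\mathsf M\mathsf R$.

The variation $\delta\nu$ of the first integral is a nonzero linear functional on $\mathcal V$, invariant under $\mathsf M$ and $\mathsf R$. Let $\mathcal V_0$ be its kernel. By (11), $\mathsf M$ has the eigenvalue $1$ twice, and it acts trivially on $\mathcal V/\mathcal V_0$. Therefore
$$\mathsf M|_{\mathcal V_0}\text{ has the simple eigenvalue }1\text{ and two eigenvalues of moduli }e^{\pm2\pi w/\nu_*}\ne1. \tag{16}$$

For large $y$, write $f^+$ in inner variables as
$$\delta\mathbf x=\delta\nu\,\partial_\nu\mathbf x_s(\rho^2,\nu_*)+\Psi(\rho^2,\nu_*)\rho^{L_0}\mathbf c,\qquad \mathbf c\in\mathbb R^3\otimes\mathbb C. \tag{17}$$
The operator $\mathsf K$ continues $f^+$ from $y$ to $e^{i\pi}y$ and then applies (7). By (9), the reflection (7) sends $\rho$ to $-\rho$ and fixes $(\nu,\mathbf x)$. So $\mathsf K$ is the substitution $\rho\mapsto e^{-i\pi}\rho$ in (17):
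$$\mathsf K(\delta\nu,\mathbf c)=(\delta\nu,\ e^{-i\pi L_0}\mathbf c). \tag{18}$$

A variation $f$ of the cone solutions is holomorphic at $y=1$, so $\mathsf Mf=f$. Its image under $dH$ is $\rho_0^{L_0}\mathbf c$.

*Injectivity.* Suppose that such an $f$ has $\mathbf c=0$. Then $\mathsf Kf=f$, and hence $\mathsf Rf=f$. So $f$ is also holomorphic at $-1$, and it is entire.

Since $\mathbf x_s(0,\nu)$ does not depend on $\nu$, we have $\delta\mathbf x=O(\rho^2)$. By (9), $\delta A,\delta C,\delta J=O(\rho^2)$ and $\delta\kappa=O(\rho)$ as $y\to\infty$ in $\mathbb C$. Liouville's theorem gives $f=0$. Hence $\delta\nu=0$ and $\delta k=\delta\kappa(1)=0$.

*The image.* Let $f\in\mathcal V_0\setminus\{0\}$ be the derivative of the cone solutions with respect to $k$. Suppose its image lies in $\Pi$. Then $f$ belongs to the plane
$$\mathcal P=\{\delta\nu=0,\ \mathbf c\in\Pi\otimes\mathbb C\}.$$
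By (18), $\mathsf K$ preserves $\mathcal P$ and has eigenvalues $e^{i\pi\eta\pm\pi\beta}$ there. In particular $\mathsf Rf=\mathsf K^{-1}f\in\mathcal P$.

If $\mathsf Rf$ were proportional to $f$, then $\mathsf Kf=\pm f$. This is impossible because $\beta\neq0$. So $f$ and $\mathsf Rf$ span $\mathcal P$.

It follows that $\mathcal P$ is invariant under $\mathsf R$ and under $\mathsf M=\mathsf K\mathsf R$, and that $|\det(\mathsf M|_{\mathcal P})|=1$. But $\mathsf M|_{\mathcal P}$ has the eigenvalue $1$. By (16), its other eigenvalue does not have modulus one. This is a contradiction. ∎

## 5. Matching and the proof of Theorem 1

**Proposition 9.** *For every $\alpha\ge0$ there are parameters $(\varepsilon_j,\nu_j,k_j)\to(0,\nu_*,w)$, with $\varepsilon_j>0$, for which the axis solution and the cone solution agree at $y_0$. They define solutions of (1) that are analytic on the axis and across the cone $y=1$.*

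*Proof.* By Lemma 8, there are linear maps $\ell:\mathbb R^3\to\mathbb R^2$ and $\Lambda:\mathbb R^3\to\mathbb R$ such that
$$\ell\circ dH=\mathrm{Id},\qquad \ker\Lambda=\operatorname{im}dH,\qquad \Lambda(z,z_3)=\operatorname{Re}(lz)+l_3z_3\ \text{ with } l\neq0.$$
The pair $(\ell,\Lambda)$ is invertible.

Let $e_j\downarrow0$ be the successive values of $\varepsilon$ at which $lc\,\varepsilon^{-i\beta}$ is real. These real values alternate in sign, and $e_{j+1}=e^{-\pi/\beta}e_j$. By Lemma 7, $|\ell\mathbf z(\varepsilon,\nu)|_\infty\le c_0\varepsilon^\eta$ for some $c_0>0$.

Put $\mathbf n=(\nu-\nu_*,k-w)$, and consider $\mathcal F=H(\nu,k)-\mathbf z(\varepsilon,\nu)$ on the box
$$|\mathbf n|_\infty\le2c_0e_j^\eta,\qquad e_{j+1}\le\varepsilon\le e_j.$$
As $j\to\infty$, uniformly on this box,
$$\ell\mathcal F=\mathbf n-\ell\mathbf z+O(e_j^{2\eta}),\qquad \Lambda\mathcal F=-\operatorname{Re}(lz)+o(e_j^\eta).$$
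For large $j$, each component of $\ell\mathcal F$ has opposite signs on the corresponding pair of faces. By Lemma 7, $\Lambda\mathcal F$ has opposite signs on the faces $\varepsilon=e_j$ and $\varepsilon=e_{j+1}$. The Poincaré–Miranda theorem gives a zero of $\mathcal F$.

At this zero, both solutions have the same $\nu$ and the same $\mathbf x$ at $y_0$. They continue each other by ODE uniqueness. ∎

*Proof of Theorem 1.* Take $\alpha=0$. The metric is flat, and $y=|t|/r$ in Minkowski coordinates. The solutions of Proposition 9 have the stated form, and (13) gives the blow-up rate. Since $\varepsilon_j\to0$, (13) also shows that infinitely many of them are inequivalent.

For $d\ge3$, regard one solution as a function of $(t,x_1,x_2,x_3)$. Its data at $t=-1$ are smooth near the closed unit ball of $\mathbb R^d$. Use the global coordinates $(\theta,\kappa)$ to cut them off outside that ball. By finite speed of propagation, any smooth solution with these data agrees with ours in the cone $|x|\le|t|$. It cannot remain smooth up to $t=0$. ∎

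## 6. Naked singularities

Fix $\alpha>0$. Steps 1–6 prove Theorem 2.

### Step 1. Continuation to $y=-1$

We claim that, for large $j$, the solution exists on $(-1,y_0]$, and that it converges uniformly there to $U_*$ as $j\to\infty$.

On compact subintervals this is continuous dependence. By (7), it remains to treat a solution that is close to $U_*$ at some $y_1<1$ and is continued toward $y=1$.

Write $\delta U=U-U_*$. While $\delta U$ is small, (O) and (10) give
$$|\delta A_y|+|\delta\kappa_y|=O(|\delta U|),\qquad (1-y)\,\delta Z_y=-\mu\,\delta Z+O\big(|\delta A|+|\delta\kappa|+(1-y)|\delta U|\big).$$
Here $\operatorname{Re}\mu=\alpha>0$. Integrating the first estimate in $y$ and the second in $-\log(1-y)$ yields
$$\sup_{[y_1,y]}|\delta U|\le c_1|\delta U(y_1)|+c_1(1-y_1)\sup_{[y_1,y]}|\delta U|,$$
with $c_1$ independent of $y$ and $y_1$. Choose $y_1$ with $c_1(1-y_1)<\frac12$. A continuity argument proves the claim.

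Fix $j$ so large that Lemma 5 applies on $(-1,y_0]$ and $\gamma/2\le\lambda\le(1+\gamma)/2$ there. Then $s$ ranges over $(-\infty,s_*)$ with $s_*<\infty$. Define the Hawking mass by $1-2m/r=|\nabla r|^2$. In this range of $y$,
$$0<\frac{2m}r=\frac{\lambda}{1+\lambda}<\frac12. \tag{19}$$

### Step 2. Null coordinates

Let $s_c$ be the value of $s$ at which $y=1$, and put $\varpi=1-\lambda(s_c)>0$. Define
$$u=-r\exp\Big(-\int\frac{ds}{y+1}\Big),\qquad v=\operatorname{sgn}(s-s_c)\,r^\varpi\exp\Big(-\varpi\int\frac{ds}{y-1}\Big).$$
Then $D_+u=D_-v=0$. With suitable integration constants, $v$ is $r^\varpi(s-s_c)$ times a positive analytic function near $s_c$.

The ratio $v/|u|^\varpi$ depends only on $s$. It has a finite negative limit at the axis, which we normalize to be $-1$. It increases strictly, and it tends to $+\infty$ as $s\to s_*$. So the quotient of the spacetime by rotations is
$$\{u<0,\ v\ge-|u|^\varpi\},\qquad g_Q=-\Omega^2du\,dv,\qquad r_u<0<r_v.$$

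### Step 3. Asymptotically flat data

A radial curve tangent to $E+\chi T$ with $|\chi|<1$ is spacelike, and along it $ds/d\log r=y+\chi$. Start from the axis with $\chi=0$, that is, along a slice of constant $t$.

Since $y>-1$, we can choose $\chi$ so that the curve reaches a point $(r_1,s_1)$ with $s_1$ as close to $s_*$ as we wish. We can also arrange that $\chi=0$ near this point. Let $v_1$ be its $v$ coordinate.

Along the future ingoing ray $v=v_1$ we have $d\log r/ds=-1/(1-y)$. Choose $s_1$ so close to $s_*$ that
$$r\ge\tfrac34r_1\quad\text{on this whole ray}. \tag{20}$$

Where $\chi=0$, the induced metric is $(1-2m/r)^{-1}dr^2+r^2d\omega^2$, and the second fundamental form has only a $dr^2$ component. For data of this form, the momentum constraint determines that component algebraically, as a multiple of $\langle p,\partial_r\phi\rangle$. Here $p/(r\sqrt W)$ is the normal derivative of $\phi$, with $W=(1-2m/r)^{-1}$. The Hamiltonian constraint is
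$$4\,\frac{dm}{dr}=\alpha\Big(1-\frac{2m}r\Big)\big(|p|^2+r^2|\partial_r\phi|^2\big). \tag{21}$$

Keep the data unchanged until slightly beyond $r_1$. Cut off $p$, and reparametrize the curve $r\mapsto\phi(r)$, so that $p=0$ and $\phi$ is constant for $r\ge r_1+\delta$. This can be done with $|p|$ and $|\partial_r\phi|$ bounded independently of $\delta$. Then solve (21) and the momentum constraint.

The result is a smooth complete data set $\Sigma\cong\mathbb R^3$. For $r\ge r_1+\delta$ it is a static Schwarzschild slice of mass $M=m(r_1)+O(\delta)$. By (19), for small $\delta$,
$$0<2M<\tfrac12r_1. \tag{22}$$

### Step 4. The development

Extend $u$ and $v$ strictly monotonically along $\Sigma$, with $u\to-\infty$ and $v\to+\infty$. Let $\mathcal D$ be the part of $\{u<0,\ v\ge-|u|^\varpi\}$ on or to the future of $\Sigma$.

On $\mathcal D\cap\{v\le v_1\}$, and slightly beyond, the self-similar solution solves the Cauchy problem. We show that the solution extends to all of $\mathcal D\cap\{v\ge v_1\}$.

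Put $1+\lambda=(1-2m/r)^{-1}=-\Omega^2/(4r_ur_v)$. The spherically symmetric equations give
$$
\begin{gathered}
rr_{uv}=\lambda r_ur_v,\qquad (\log\Omega^2)_{uv}=-2r_{uv}/r-\alpha\langle\phi_u,\phi_v\rangle,\\
\nabla_v(r\phi_u)=-r_u\phi_v,\qquad \nabla_u(r\phi_v)=-r_v\phi_u,\\
m_u=-\alpha r^2\Omega^{-2}r_v|\phi_u|^2,\qquad m_v=-\alpha r^2\Omega^{-2}r_u|\phi_v|^2 .
\end{gathered}\tag{23}
$$
The first two lines form a semilinear wave system in $1+1$ dimensions, which propagates the constraints. By the standard continuation criterion, it suffices to bound $(\log r,\log\Omega,\phi)$ in $C^1$ on the past of each point of this region.

Each ingoing ray in the region starts on $\Sigma\cap\{r\ge r_1\}$. Each outgoing ray starts there or on $v=v_1$. As long as $r_u<0<r_v$, the last line of (23) and (20) give
$$0\le m\le M,\qquad r\ge\tfrac34r_1,\qquad 0\le\lambda\le\frac{2M}{r-2M}.$$
By (22),
$$\int_{3r_1/4}^\infty\frac{2M\,dr}{r(r-2M)}\le\log3.$$
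Integrating $rr_{uv}=\lambda r_ur_v$ along outgoing and ingoing rays, respectively, we find
$$|r_u|_{\rm initial}\le|r_u|\le3|r_u|_{\rm initial},\qquad \tfrac13(r_v)_{\rm initial}\le r_v\le(r_v)_{\rm initial}. \tag{24}$$
So the signs persist, and $r$, $r_u$, $r_v$ and $\log\Omega$ are bounded on the past of each point.

The second line of (23) gives
$$\partial_v|r\phi_u|\le|r_u||\phi_v|,\qquad \partial_u|r\phi_v|\le r_v|\phi_u|.$$
Gronwall's inequality in $u+v$ bounds $|d\phi|$. Since $\mathbb H^2$ is complete, $\phi$ stays in a compact set. The equation for $\Omega$ then bounds $d\log\Omega$.

We obtain a smooth future development $\mathcal M$ with quotient $\mathcal D$. By (24), $r_v>0$ everywhere and $r\to\infty$ along every outgoing ray. This is property 1. Property 2 is (13).

### Step 5. Maximality

Suppose $\mathcal M$ is a proper subset of the maximal future development. Then some future timelike curve in $\mathcal M$, starting on $\Sigma$, has an endpoint $o$ in that development with $o\notin\mathcal M$. By global hyperbolicity, $J^-(o)\cap J^+(\Sigma)$ is compact.

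Along the curve, $(u,v)$ increases to a limit $(u_\infty,v_\infty)$ with $v_\infty=\infty$ or $u_\infty=0$. The projection of the past of the curve contains $\mathcal D\cap\{u<u_\infty,\ v<v_\infty\}$.

If $v_\infty=\infty$, this past meets $\Sigma$ in an unbounded set, which contradicts compactness.

If $u_\infty=0$, then $v_\infty\ge0$. So the past contains points with $y=y_0$ and $r\to0$. In a warped product with fibre $S^2$, the bivector tangent to the sphere is an eigenvector of the curvature operator. Its eigenvalue is
$$\frac{1-|\nabla r|^2}{r^2}=\frac{\lambda}{(1+\lambda)r^2}. \tag{25}$$
This is unbounded at those points, which again contradicts compactness. Hence $\mathcal M$ is maximal.

### Step 6. Incompleteness of null infinity

Let $\{u=u_0\}$ be an outgoing cone that leaves $\Sigma$ at a radius $r_0>r_1+\delta$. It lies in the Schwarzschild region. Take its affine generator $L$ with $Lr=1$. Then $\underline Lr=-(1-2M/r)\le-\frac13$ on the cone.

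Integrate the first bound in (24) over $u$. For $u_0\le u<0$ and every point $(u_0,v)$ of the cone, this gives
$$r(u_0,v)-r(u,v)\le3r_0.$$
By Raychaudhuri's equation, $r$ is a concave function of the affine parameter along radial null geodesics. So every ingoing geodesic with initial tangent $\underline L$ has affine length at most $9r_0$. This is property 3, and Theorem 2 is proved. ∎

### Proof of Theorem 3

Take $\alpha=\frac12$, and regard $\phi$ as a map into the upper half-plane. On $\mathcal M\times\mathbb T^2$ define
$$\hat g=g+\mathsf G_{ab}\,d\vartheta^ad\vartheta^b=g+\frac{|d\vartheta^1+\phi\,d\vartheta^2|^2}{\operatorname{Im}\phi}.$$
Since $\det\mathsf G=1$, the standard Kaluza–Klein formulas are
$$\widehat{\operatorname{Ric}}_{ij}=\operatorname{Ric}_{ij}-\tfrac14\operatorname{tr}(\mathsf G^{-1}\partial_i\mathsf G\,\mathsf G^{-1}\partial_j\mathsf G),\qquad \widehat{\operatorname{Ric}}_{ia}=0,\qquad \widehat{\operatorname{Ric}}{}^a{}_b=-\tfrac12\nabla^i(\mathsf G^{-1}\partial_i\mathsf G)^a{}_b,$$
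where $i,j$ are indices on $\mathcal M$. The trace equals $2h_{ij}$, and the last expression vanishes exactly when $\phi$ is a wave map. So $\hat g$ is Ricci-flat.

Its data on $\Sigma\times\mathbb T^2$ are smooth and complete. Outside a compact set they are a Schwarzschild slice times a flat torus.

Curves of $\mathcal M$ lift with constant $\vartheta$, and this preserves causal character, geodesics and affine parameters. The metric $\hat g$ is still a warped product with fibre $S^2$, so (25) holds for it. The argument of Step 5 therefore shows that $\mathcal M\times\mathbb T^2$ is the maximal future vacuum development. Step 4, formula (25) and Step 6 give the three stated properties. ∎
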